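\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\sinc}{sinc}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\Ac{\mathcal A}
\def\Ec{\mathcal E}
\def\Fc{\mathcal F}
\def\Hc{\mathcal H}
\def\Tc{\mathcal T}
\def\gfrak{\mathfrak g}
\def\Es{\mathsf E}
\def\Fs{\mathsf F}
\def\qs{\mathsf q}
\def\half{\frac12}
\def\re{\operatorname{Re}}

\title{Matsumoto--Yor processes on affine root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

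\begin{document}

\begin{abstract}
The Matsumoto--Yor theorem turns a Brownian motion, by a deterministic path transform, into a diffusion governed by the quantum Toda chain. It has been extended to finite root systems and to Jordan algebras. We prove it for every affine root system, twisted or not. The transform consists in solving the affine Toda field equation with the Brownian path as incoming wave. Its output is the diffusion of the non-stationary affine Toda equation, started at time $-\infty$. In rank one, it is the almost sure limit of $n$ alternating geometric Pitman transforms started at time $-\log(n^2/2)$.

The proof starts from a Matsumoto--Yor property with random initial data, which holds for general potentials and uses no integrability.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and literature}
Let $X$ be a Brownian motion with drift $\mu$. Pitman \cite{Pit} discovered that $X_t-2\inf_{s\le t}X_s$ is a Markov process, although it carries less information than $X$. The geometric form of this statement replaces the infimum by an exponential functional.

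\begin{thm}[Matsumoto--Yor \cite{MY}]\label{thm:MY}
The process $\Lambda_t=X_t+\log\int_0^te^{-2X_s}ds$ is a diffusion with generator $\half\partial_x^2+\big(\partial_x\log K_\mu(e^{-x})\big)\partial_x$, where $K_\mu$ is the Macdonald function. Given $(\Lambda_s\,;\,s\le t)$, the variable $e^{X_t}$ has a generalized inverse Gaussian law depending only on $\Lambda_t$.
\end{thm}

This is the case $SL_2$ of a general theory. Biane, Bougerol and O'Connell \cite{BBO} attach a transform to each simple root of a finite root system, and compose these along the longest element of the Weyl group. O'Connell \cite{OC} in type $A$, then Chhaibi \cite{Chh} in all finite types, proved that the resulting geometric transform maps Brownian motion to the diffusion of the quantum Toda chain. In another direction, Rider and Valk\'o \cite{RV} and Arista, Bisi and O'Connell \cite{ABO} replace scalars by positive definite matrices. Chhaibi and Defosseux \cite{CD}, whose paper is our starting point, treat all symmetric cones. Each of these results rests on a finite-dimensional group and on an explicit intertwining kernel.

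Affine root systems are the next natural case. At zero temperature and in type $A_1^{(1)}$, Bougerol and Defosseux \cite{BD} showed that infinitely many Pitman transforms, followed by a correction of L\'evy type, produce a space-time Brownian motion conditioned to stay in the affine Weyl chamber. At positive temperature, the expected generator is that of the non-stationary affine Toda equation. This equation is familiar from Whittaker functions of loop groups and from instanton counting \cite{Eti,Bra}; see \cite{DFK} for recent difference analogues. To our knowledge, no Matsumoto--Yor theorem is known for it, even in rank one. The Weyl group has no longest element, and no finite-dimensional intertwining kernel is available.

\subsection{Objects of interest and contributions}
Our object is a nonlinear wave equation driven by a Brownian path. We prove three results about it.

First, it yields a Matsumoto--Yor property for a general potential, provided that one starts from suitable random data (Theorem \ref{thm:general}). This covers sums of exponentials along arbitrary vectors, such as non-crystallographic roots.

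Second, for every affine root system, the random data are forgotten as the starting time goes to $-\infty$. What remains is a deterministic, causal path transform, whose definition involves neither the drift nor any special function. It maps Brownian motion to the affine Whittaker process, and we identify the information that it discards and its conditional law. This is the Main Theorem \ref{thm:main}.

Third, in type $A_1^{(1)}$ this transform is the limit of iterated geometric Pitman transforms (Theorem \ref{thm:iterates}). This is the geometric counterpart of \cite{BD}, with a new feature: time has to be shifted by $\log(n^2/2)$ after $n$ transforms.

\section{Intuition and statement of the main theorems}

\subsection{A wave equation behind the Matsumoto--Yor transform}
Given two real paths $X$ and $Y$, set
\begin{equation}\label{eq:liouville}
\Phi(t,\sigma)=X_t+Y_\sigma+\log\Big(1+\int_0^te^{-2X_s}ds\int_\sigma^\infty e^{-2Y_u}du\Big).
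\end{equation}
As a function of $t$, this is a transform of $X$ of the kind found in Theorem \ref{thm:MY}. As a function of both variables, it is Liouville's solution of $\partial_t\partial_\sigma\Phi=U'(\Phi)$, where $U(x)=\half e^{-2x}$. Now $U$ is also the potential of which $K_\mu(e^{-x})$ is an eigenfunction. We shall give up the formula and keep the equation.

Let $U(r,x)\ge0$ be a potential on $\R\times\R^d$ and let $X$ be a continuous path in $\R^d$. A \emph{solution driven by $X$} is a continuous field $\Phi$ such that $\int_\sigma^\infty U(t+u,\Phi(t,u))du$ is locally bounded in $(t,\sigma)$ and
\begin{equation}\label{eq:wave}
\Phi(t,\sigma)-\Phi(s,\sigma)=X_t-X_s-\int_s^t\!\int_\sigma^\infty\nabla U\big(s'+u,\Phi(s',u)\big)\,du\,ds' .
\end{equation}
Thus $\partial_t\partial_\sigma\Phi=\nabla U(t+\sigma,\Phi)$, and the increments of $X$ are those of $\Phi$ on the line $\sigma=+\infty$.

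\subsection{The theorem for a general potential}
Let $X$ be a Brownian motion in $\R^d$ with drift $\mu$ and $X_0=0$. We assume the following.

\smallskip
\noindent{\bf (H)} \emph{$U$ is smooth, its derivatives of order one and two are bounded by a multiple of $U$, and $\int_0^\infty U(r,X_r)dr<\infty$ almost surely.}
\smallskip

Set $\psi(r,x)=\E\exp\big(-\int_0^\infty U(r+u,x+X_u)du\big)$ and $h=e^{\langle\mu,x\rangle-|\mu|^2r/2}\psi$, so that
\begin{equation}\label{eq:toda}
\partial_rh+\half\Delta h=Uh .
\end{equation}
Let $\P_{r,x}$ be the law of a Brownian motion $\omega$ with drift $\mu$, started from $x$ at time $r$ and weighted by $\exp(-\int_r^\infty U(u,\omega_u)du)/\psi(r,x)$. It is the law of the diffusion with generator
\begin{equation}\label{eq:generator}
\half\Delta+\langle\nabla\log h(r,\cdot),\nabla\rangle .
\end{equation}

\begin{thm}[Matsumoto--Yor property, general potential]\label{thm:general}
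Assume (H), and let $Y$ have law $\P_{0,\lambda}$ and be independent of $X$. Almost surely, there is a unique solution on $[0,\infty)^2$ driven by $X$ with $\Phi(0,\cdot)=Y$. The process $\Lambda_t=\Phi(t,0)$ has law $\P_{0,\lambda}$. Given $(\Lambda_s\,;\,s\le t)$, the path $(\Phi(t,r-t)\,;\,r\ge t)$ has law $\P_{t,\Lambda_t}$.
\end{thm}

\subsection{Affine root systems, definitions}
Let $\alpha_0,\dots,\alpha_d$ span $\R^d$, and suppose that the numbers $2\langle\alpha_i,\alpha_j\rangle/|\alpha_i|^2$ form an indecomposable Cartan matrix of affine type. Choose $c_i>0$ with $\sum c_i\alpha_i=0$ and set
\begin{equation}\label{eq:affine}
U(r,x)=e^{-r}V(x),\qquad V(x)=\sum_{i=0}^dc_ie^{-\langle\alpha_i,x\rangle}.
\end{equation}
The simple affine roots are the forms $r+\langle\alpha_i,x\rangle$ on space-time, and \eqref{eq:toda} is the non-stationary affine Toda equation. The common scale of the $\alpha_i$ is arbitrary, so all positive levels are covered by Brownian scaling. Hypothesis (H) holds when $\mu$ lies in the alcove
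$$\Ac=\{\mu\in\R^d\ ;\ 1+\langle\alpha_i,\mu\rangle>0\text{ for all }i\}.$$
As $r\to-\infty$, the potential confines the diffusion near the minimum $0$ of $V$. The next statement is proved in the Appendix.

\begin{proposition}\label{prop:entrance}
Let $\mu\in\Ac$. There is a process $(\Lambda_r\,;\,r\in\R)$, unique in law, with generator \eqref{eq:generator} and tending to $0$ at $-\infty$. It satisfies $\E\sup_{r\le-n}|\Lambda_r|\le Ce^{-cn}$ for $n\ge0$ and some $c,C>0$.
\end{proposition}

We call it the \emph{affine Whittaker process} with parameter $\mu$. We next define a class of solutions on $\R^2$. Informally, they tend to the minimum of $V$ as $t+\sigma\to-\infty$, and they are no rougher than Brownian motion.

\begin{definition}\label{def:tame}
A path $y:[0,\infty)\to\R^d$ is \emph{regular} if $y(v)/v$ converges to a point of $\Ac$, if its $\frac13$-H\"older constants $H_k$ on $[k,k+1]$ satisfy $\sum_{k\le n}e^{aH_k}=O(n)$ for every $a>0$, and if, along $N=2,4,8,\dots$,
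\begin{equation}\label{eq:qv}
\sum_{j=1}^{N-1}\osc\Big(y\,;\Big[\log\frac N{j+1},\log\frac Nj\Big]\Big)^2=O(\log N).
\end{equation}
A solution $\Phi$ is \emph{tame} if the following hold for all integers $t,\sigma$, as the integer $n$ tends to infinity.
\begin{enumerate}
\item[(i)] $\sup_{s\le t}|\Phi(s,-n)|\to0$ and $\sup_{u\le-n}|\Phi(t,u)|\to0$.
\item[(ii)] $\int_\sigma^\infty e^{-u}V(\Phi(-n,u))du=o(e^n)$.
\item[(iii)] The path $v\mapsto\Phi(t,\sigma+v)$ is regular.
\end{enumerate}
\end{definition}

\subsection{Main theorem}
The first statement is deterministic.

\begin{thm}[The affine Pitman transform]\label{thm:unique}
A continuous path $X:\R\to\R^d$ drives at most one tame solution $\Phi$. If two paths have the same increments up to time $t_1$, their tame solutions agree for $t\le t_1$.
\end{thm}

When $\Phi$ exists we set $\Tc X(t)=\Phi(t,0)$. We write $\Fc^X_t$ for the $\sigma$-field generated by the increments of $X$ before time $t$, and $\Fc_t^\Lambda=\sigma(\Lambda_s\,;\,s\le t)$. All $\sigma$-fields are completed.

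\begin{thm}[Main Theorem]\label{thm:main}
Let $X$ be a two-sided Brownian motion with drift $\mu\in\Ac$. Almost surely it drives a tame solution $\Phi$, which is adapted to $(\Fc^X_t)$. Moreover:
\begin{enumerate}
\item $\Lambda=\Tc X$ is the affine Whittaker process with parameter $\mu$. In particular it is Markov in its own filtration.
\item Given $\Fc_t^\Lambda$, the path $(\Phi(t,r-t)\,;\,r\ge t)$ has law $\P_{t,\Lambda_t}$.
\item This path and $\Fc^\Lambda_t$ together generate $\Fc_t^X$. In particular $\Fc_t^\Lambda\subsetneq\Fc_t^X$.
\end{enumerate}
\end{thm}

\subsection{Iterated Pitman transforms}
Consider type $A_1^{(1)}$, with $d=1$, $\alpha_1=-\alpha_0=\alpha>0$ and $V(x)=4\alpha^{-2}\cosh(\alpha x)$. The geometric Pitman transforms started at time $t_0$ are
$$T_iX(t)=X_t+\frac2{\alpha_i}\log\int_{t_0}^te^{-s-\alpha_iX_s}ds,\qquad t>t_0,\quad i=0,1 .$$
If $1+\alpha_i\mu<0$ one may take $t_0=-\infty$, and we write $S_i$ for that transform. By the Brownian Burke theorem \cite{OY}, $S_iX$ has the increments of a Brownian motion whose drift is the reflection of $\mu$ in the wall $1+\alpha_i\mu=0$. Hence, if $\alpha\mu$ is not an odd integer, finitely many such steps produce a Brownian motion $X^+$ with drift $\mu^+\in\Ac$. We set $\Tc X=\Tc X^+$.

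\begin{thm}[Limit of geometric Pitman transforms]\label{thm:iterates}
Suppose that $\alpha\mu$ is not an odd integer. Let $X^{(n)}=\cdots T_1T_0T_1X$, with $n$ transforms started at $t_0=-\log(n^2/2)$. Almost surely, locally uniformly in $t\in\R$,
$$X^{(n)}_t-X^{(n)}_0\longrightarrow\Tc X(t)-\Tc X(0).$$
Consequently, if the transforms are started at time $0$, the increments of $t\mapsto X^{(n)}_{t+\log(n^2/2)}$ converge in law to those of the affine Whittaker process with parameter $\mu^+$.
\end{thm}

Passing to increments loses nothing, since $\Tc X$ vanishes at $-\infty$.

\section{Further comments and examples}

\subsection{The classical case}
Take $U=\half e^{-2x}$ and $\mu>0$ in Theorem \ref{thm:general}. By \eqref{eq:liouville},
$$e^{\Lambda_t}=e^{X_t}\Big(e^\lambda+J\int_0^te^{-2X_s}ds\Big),\qquad J=e^\lambda\int_0^\infty e^{-2Y_u}du .$$
Dufresne's identity \cite{Duf} shows that $J$ has density proportional to $u^{-\mu-1}\exp(-\half e^{-\lambda}(u+u^{-1}))$. This is the generalized inverse Gaussian law. As $\lambda\to-\infty$ it concentrates at $1$, and the transform of Theorem \ref{thm:MY} appears.

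In this example only one functional of $Y$ matters. In the affine case, the whole path $\Phi(t,\cdot)$ takes the place of the generalized inverse Gaussian variable. Theorem \ref{thm:main}(3) is then an affine form of the geometric Robinson--Schensted correspondence of \cite{Chh}.

\subsection{Origin of the tools}
Theorem \ref{thm:general} expresses the invariance of a Gibbs measure under a wave equation, a classical fact on time slices \cite{MV}. Brownian data on characteristic lines appear in \cite{BJ} for wave maps. The zero curvature form of the Toda field equations comes from \cite{LS,MOP}. Our uniqueness proof follows the pattern of the Borg--Marchenko theorem, in which an entire function built from two operators is shown to be constant; see \cite{Ben}. The link between geometric Pitman transforms and Sturm--Liouville equations was observed in \cite{BBO2}.

\subsection{What is not proved}
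We expect an analogue of Theorem \ref{thm:iterates} along suitable infinite reduced words in every affine type. Our proof uses Krein's inverse spectral theorem and is limited to rank one. In higher rank, we obtain $\Tc$ from Theorem \ref{thm:unique}, and as a limit in probability of the transforms of Theorem \ref{thm:general}. We treat neither drifts on the walls nor affine analogues of the Jordan algebra processes of \cite{CD}.

\section{Affine Lie algebras and Krein strings}

We collect here the classical results that we use. In the sequel, $c$ and $C$ are positive constants which may change from line to line.

\begin{proposition}[\cite{Kos}; \cite{Kac}, Sections 8.3, 8.6 and 14.3]\label{prop:kac}
There are a finite-dimensional complex simple Lie algebra $\gfrak$ graded by a finite cyclic group, an identification $\gfrak_0=\C^d$, and elements $e_i\in\gfrak_1$, $f_i\in\gfrak_{-1}$, $0\le i\le d$, with the following properties.
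\begin{enumerate}
\item $\gfrak_0$ consists of commuting semisimple elements. For $x\in\R^d$,
$$[x,e_i]=\langle\alpha_i,x\rangle e_i,\qquad[x,f_i]=-\langle\alpha_i,x\rangle f_i,\qquad[e_i,f_j]=\delta_{ij}c_i\alpha_i .$$
\item For a suitable Hermitian inner product, $(\ad e_i)^*=\ad f_i$.
\item The centralizer of $\sum e_i$ is a Cartan subalgebra of $\gfrak$.
\end{enumerate}
\end{proposition}

A \emph{string} is a pair $\gamma=(\gamma_0,\gamma_1)$ of continuous nondecreasing functions on $[0,\infty)$, vanishing at $0$ and parametrized so that $\gamma_0(m)+\gamma_1(m)=m$. This is a diagonal canonical system. A \emph{$\gamma_i$-step} is an interval on which only $\gamma_i$ increases. We consider the equations
\begin{gather}
-dW=z\,(d\gamma_0-W^2d\gamma_1),\label{eq:string}\\
dA=zB\,d\gamma_0,\qquad dB=zA\,d\gamma_1,\qquad A(0)=1,\quad B(0)=0.\notag
\end{gather}
For fixed $m$, put $D(z)=A(z)+B(z)$ and $\tau(m)=\int_0^m\sqrt{\gamma_0'\gamma_1'}$. On the imaginary axis, $A$ is real and $B$ is imaginary.

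\begin{proposition}[Krein, de Branges; see \cite{KW,dB,Rem}]\label{prop:krein}\
\begin{enumerate}
\item For $z>0$, equation \eqref{eq:string} has a unique solution $W_m$, $m\ge0$, with values in $[0,\infty]$. The \emph{Weyl function} $q(z)=W_0$ determines $\gamma$. Strings converge locally uniformly if and only if their Weyl functions converge pointwise.
\item If $q$ is finite and nonzero, then $q(z)=\beta z+\int\frac z{z^2+x^2}\nu(dx)$, with $\beta\ge0$ and an even \emph{spectral measure} $\nu$. Hence $z^{-1}\le q(z)/q(1)\le z$ for $z\ge1$.
\item $D$ is entire, $|D(z)|\le e^{m|z|}$, and $\int|D(ix)|^{-2}\frac{dx}{\pi(1+x^2)}\le e^m$. The function $D(z)e^{-\tau(m)z}$ is outer in $\{\re z>0\}$. In particular $z^{-1}\log D(z)\to\tau(m)$ as $z\to+\infty$.
\item The entire functions $f$ of exponential type at most $\tau(m)$ with $\|f\|^2=\frac1\pi\int|f(ix)/D(ix)|^2dx<\infty$ form a Hilbert space $\Hc(D)$, with reproducing kernel
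$$K(z,w)=\frac{A(z)\overline{B(w)}+B(z)\overline{A(w)}}{z+\bar w}.$$
One has $\int|f(ix)|^2\nu(dx)\le\|f\|^2$, with equality if $[0,m]$ contains no step.
\end{enumerate}
\end{proposition}

\section{Proofs for a general potential}

\begin{proof}[Proof of Theorem \ref{thm:general}]
{\bf Step 1: Existence and uniqueness.}
Fix $L\in(0,\infty]$, replace the bound $\infty$ in \eqref{eq:wave} by $L$, and condition on $Y$. The equation is then an ordinary differential equation for $\Phi(t,\cdot)-X_t-Y$ in the space of bounded continuous functions on $[0,L)$. By (H), bounded shifts of the arguments change $U$ by bounded factors. Since $\int_0^LU(u,Y_u)du<\infty$, the vector field is bounded and Lipschitz on bounded sets, and there is a unique maximal solution. Put
$$N_t=\int_0^LU(t+u,\Phi(t,u))du,\qquad\Gamma_t=\int_0^L\nabla U(t+u,\Phi(t,u))du .$$
It\^o's formula and the identity $\int_0^L\langle\nabla U,\int_u^L\nabla U\rangle du=\half|\Gamma_t|^2$ give
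$$dN_t=\langle\Gamma_t,dX_t\rangle-\half|\Gamma_t|^2dt+\Big(\int_0^L(\partial_r+\tfrac12\Delta)U\,du\Big)dt .$$
Thus $e^{-Ct}N_t$ is a nonnegative local supermartingale up to the explosion time, and it is almost surely bounded. The vector field has norm at most $CN_t$, so there is no explosion.

\medskip
{\bf Step 2: Exchanging the two ways around a rectangle.}
Let $L,T<\infty$. A field on $[0,T]\times[0,L]$ defines two paths indexed by $r=t+\sigma$. The path $\omega$ follows the left side $t=0$ and then the top side $\sigma=L$. The path $\omega'$ follows the bottom side and then the right side. By Step 1, the wave equation determines $\omega'$ from $\omega$, almost everywhere for Wiener measure started at $\lambda$. We claim that $\omega\mapsto\omega'$ preserves Wiener measure weighted by $\exp(-\int_0^{L+T}U(r,\omega_r)dr)$.

It suffices to treat smooth nonnegative potentials with compact support in $x$. Indeed, a large cutoff does not change a given solution on the rectangle, and dominated convergence applies. Under a probability $\Q$, let $\Lambda$ and $Y$ be independent standard Brownian motions started at $\lambda$, and solve
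$$\Phi(t,\sigma)=\Lambda_t+Y_\sigma-\lambda+\int_0^t\!\int_0^\sigma\nabla U(s+u,\Phi(s,u))\,du\,ds .$$
Given $Y$, the process $\Gamma$ is bounded and adapted to $\Lambda$, and $d\Phi(t,L)=d\Lambda_t+\Gamma_tdt$. By Girsanov's theorem, $\omega$ is a Brownian motion under
$$\Q_1=\exp\Big(-\int_0^T\langle\Gamma_t,d\Lambda_t\rangle-\half\int_0^T|\Gamma_t|^2dt\Big)\Q .$$
Let $I_{\rm left}$, $I_{\rm right}$, $I_{\rm bottom}$ and $I_{\rm top}$ be the integrals of $U$ along the four sides, and let $R$ be the integral of $(\partial_r+\half\Delta)U$ over the rectangle. As in Step 1,
$$I_{\rm right}-I_{\rm left}=\int_0^T\langle\Gamma_t,d\Lambda_t\rangle+\half\int_0^T|\Gamma_t|^2dt+R .$$
Hence $\Q_1=e^{R+I_{\rm left}-I_{\rm right}}\Q$. Exchanging $t$ and $\sigma$, the path $\omega'$ is a Brownian motion under $\Q_2=e^{R+I_{\rm bottom}-I_{\rm top}}\Q$. The claim follows from
$$e^{-I_{\rm left}-I_{\rm top}}\,\Q_1=e^{R-I_{\rm right}-I_{\rm top}}\,\Q=e^{-I_{\rm bottom}-I_{\rm right}}\,\Q_2 .$$

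\medskip
{\bf Step 3: The limit $L\to\infty$.}
The restriction of $\P_{0,\lambda}$ to $[0,L+T]$ is the measure of Step 2 multiplied by $h(L+T,\omega_{L+T})/h(0,\lambda)$. It is preserved too, because $\omega$ and $\omega'$ have the same endpoint.

Now build $\omega$ from $Y$ on $[0,L]$, followed by the increments of $X$ on $[0,T]$. Let $M_r$ be the density of $\P_{0,\lambda}$ on $[0,r]$ with respect to Brownian motion with drift $\mu$. It is a bounded martingale. The law of $\omega$ has density $M_L$, and $\E|M_{L+T}-M_L|\to0$. So the total variation distance between the law of $\omega'$ and the restriction of $\P_{0,\lambda}$ tends to $0$.

Finally, the vector fields of Step 1 converge uniformly on bounded sets as $L\to\infty$, and therefore so do the solutions on $[0,T]$. We conclude that the path which follows $\Phi(\cdot,0)$ up to time $T$, and then $\Phi(T,\cdot)$, has law $\P_{0,\lambda}$. Both assertions follow from the Markov property of this law.
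\end{proof}

\section{Proofs in the affine setting}

\subsection{Proof of Theorem \ref{thm:unique}: Uniqueness}
For $x\in\R^d$ put
$$\Es_x=\sum_ie^{-\langle\alpha_i,x\rangle}\ad e_i,\qquad\Fs_x=\sum_ie^{-\langle\alpha_i,x\rangle}\ad f_i .$$
Thus $\Es_x=e^{-\ad x}\Es_0e^{\ad x}$. We use the coordinates $\tau=e^{-\sigma}$ and $\eta=e^{-t}$ along with $\sigma$ and $t$. For a solution $\Phi$ and $z\in\C$, define $G(t,\sigma;z)$ by $\partial_\tau G=z\Es_\Phi G$, with $G=1$ at $\tau=0$. The coefficient is integrable at $\tau=0$. The operator $G$ is an automorphism of $\gfrak$, it is entire in $z$, and its coefficient of $z^k$ raises the degree by $k$. Moreover
\begin{equation}\label{eq:mass}
\log\|G^{\pm1}\|\le C|z|\int_\sigma^\infty e^{-u}V(\Phi(t,u))du .
\end{equation}

\begin{lemma}[Zero curvature]\label{lem:flat}
For $z\ne0$, the operator $M=e^{\ad\Phi}Ge^{-\ad X}$ satisfies $\partial_\eta M=z^{-1}(\Fs_\Phi M-M\Fs_X)$.
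\end{lemma}

\begin{proof}
The field $\Psi=\Phi-X$ is $C^1$ in $t$, and $\partial_t\Psi\to0$ as $\sigma\to\infty$. Put $\mathsf A=-ze^{-\sigma}\Es_\Psi$ and $\mathsf C=-\ad\partial_t\Psi-z^{-1}e^{-t}\Fs_X$. By Proposition \ref{prop:kac},
$$\partial_t\mathsf A-\partial_\sigma\mathsf C+[\mathsf A,\mathsf C]=\ad\big(\partial_\sigma\partial_t\Psi-e^{-t-\sigma}\nabla V(\Phi)\big)=0 .$$
The operator $\hat G=e^{\ad X}Ge^{-\ad X}$ solves $\partial_\sigma\hat G=\mathsf A\hat G$, and hence so does $\partial_t\hat G-\mathsf C\hat G$. Comparing at $\sigma=\infty$ gives $\partial_t\hat G-\mathsf C\hat G=z^{-1}e^{-t}\hat G\Fs_X$. It remains to write $M=e^{\ad\Psi}\hat G$.
\end{proof}

Let $\Phi$ and $\Phi'$ be tame solutions driven by the same path up to time $t_1$. Set
$$P=G(G')^{-1},\qquad Q=e^{\ad\Phi}Pe^{-\ad\Phi'} .$$
The path $X$ cancels, and for $t\le t_1$ we obtain
\begin{equation}\label{eq:PQ}
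\partial_\tau P=z(\Es_\Phi P-P\Es_{\Phi'}),\qquad\partial_\eta Q=z^{-1}(\Fs_\Phi Q-Q\Fs_{\Phi'}).
\end{equation}
Fix integers $t\le t_1$ and $\sigma$. We show that $P$ is a polynomial in $z$, and then that it is constant.

\medskip
{\bf Step 1: An invariant cone.}
Equip $\End(\gfrak)$ with the Hilbert--Schmidt norm and let $\Ec Q=[\Es_0,Q]$. Then $\Ec^*Q=[\Fs_0,Q]$. Since $[\Es_0,\Fs_0]=\ad\sum c_i\alpha_i=0$, the operator $\Ec$ is normal. Restrict $z$ to a ray on which $\re(z\lambda)\neq0$ for all nonzero eigenvalues $\lambda$ of $\Ec$. Decompose $Q=Q_++Q_0+Q_-$ orthogonally according to the sign of $\re(z\lambda)$, so that $Q_0\in\ker\Ec$. The eigenvalues of $z^{-1}\Ec^*$ have real parts of the same signs. Put
$$\qs(Q)=|Q_0|^2+|Q_-|^2-|Q_+|^2 .$$

A \emph{vertical move} increases $\tau$ by $\ell$, where $1\le|z|\ell\le4$. Its size $\omega$ is the oscillation of $(\Phi,\Phi')$ along it. A \emph{horizontal move} increases $\eta$ by $|z|$. Its size $\omega$ is the supremum of $|(\Phi,\Phi')|$ along it. Let $\tilde Q$ be the value of $Q$ after a move of size $\omega\le1$. For a vertical move we claim that
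\begin{equation}\label{eq:lyap}
\qs(\tilde Q)\le\qs(Q)-c\big(|Q_+|^2+|Q_-|^2\big)+C\omega^2|Q|^2 .
\end{equation}

To see this, let $(x,x')$ be the increment of $(\Phi,\Phi')$ since the beginning of the move, and let $\rho Q=(\ad x)Q-Q(\ad x')$. Then $\tilde Q$ is obtained by solving the linear equation with coefficient $ze^{-\rho}\Ec e^{\rho}$, and applying the final value of $e^\rho$. So $\tilde Q=(e^{z\ell\Ec}+\mathsf N)Q$ with $\|\mathsf N\|\le C\omega$. Every $x\in\R^d$ is of the form $[\sum e_i,\sum s_if_i]$, so $\rho$ is a commutator with $\Ec$. The compressions of $\rho$ and $[\Ec,\rho]$ to $\ker\Ec$ therefore vanish. By Duhamel's formula, the compression of $\mathsf N$ is $O(\omega^2)$. Expanding $\qs(\tilde Q)$, we find that the terms involving $\mathsf N$ are at most
$$C\omega(|Q_+|+|Q_-|)|Q|+C\omega^2|Q|^2 .$$
Young's inequality gives \eqref{eq:lyap}.

For a horizontal move, \eqref{eq:PQ} directly gives \eqref{eq:lyap} with $\omega$ in place of $\omega^2$. Since $2|Q_+|^2=|Q|^2-\qs(Q)$, there are $\varepsilon,\delta>0$ such that, for every move of size at most $\delta$,
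\begin{equation}\label{eq:cone}
\qs(Q)\le\varepsilon|Q|^2\quad\Longrightarrow\quad\qs(\tilde Q)\le\qs(Q)-2\varepsilon|Q|^2 .
\end{equation}
Once this happens, $-\qs$ is positive and is multiplied by at least $1+2\varepsilon$ at each further such move.

\medskip
{\bf Step 2: $Q$ stays out of the cone.}
Let $|z|$ be large, and let $N$ be the power of $2$ with $1\le|z|e^{-\sigma}/N<2$. Let $Q^j$ be the value of $Q$ at time $t$ and $\tau=je^{-\sigma}/N$. Let $\omega_j$ be the size of the move from $Q^j$ to $Q^{j+1}$, and put $j_0=\lceil\sqrt{\log N}\rceil$.

For $j_0\le j<N$, regularity gives $\omega_j\le Cj_0^{-1/3}\log\log N$. For $j\ge N$, the sizes tend to $0$ uniformly, because $\Phi(t,\cdot)$ and $\Phi'(t,\cdot)$ are uniformly continuous on $(-\infty,\sigma]$ by (i). So all vertical moves beyond $j_0$ have size at most $\delta$ when $|z|$ is large. We claim that
\begin{equation}\label{eq:outside}
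\qs(Q^j)>\varepsilon|Q^j|^2\qquad\text{for all }j\ge j_0 .
\end{equation}
Suppose that this fails for some $j$. Choose an integer $n$ so large that $|(\Phi,\Phi')(s,-n)|\le\delta$ for all $s\le t$. Go from $Q^j$ to the point $(t,-n)$ by vertical moves, and continue by horizontal moves. By \eqref{eq:cone}, $\log|Q(s,-n)|\ge ce^{-s}/|z|$ as $s\to-\infty$. But \eqref{eq:mass} and (ii) give $\log|Q(s,-n)|\le o(e^{-s})$ along the integers. This proves \eqref{eq:outside}.

\medskip
{\bf Step 3: Polynomial growth.}
We first bound $Q^{j_0}$. Parametrize the vertical line by $\sigma+v$. By regularity, $e^{-v}V(\Phi)$ and $e^{-v}V(\Phi')$ decay exponentially in $v$. So at $v=\kappa\log N$, with $\kappa$ large, \eqref{eq:mass} gives $|P|\le C$, and hence $|Q|\le N^C$.

Now decrease $v$ to $\log(N/j_0)$. Let $H_k$ be the H\"older constants of the pair of paths. By the description of $\tilde Q$ in Step 1, crossing all or part of $[k,k+1]$ increases $\log|Q|$ by at most $CH_k+CNe^{-k}e^{CH_k}$. For $k\le\kappa\log N$, regularity gives $\sum H_k=O(\log N)$ and $\max e^{CH_k}=O(\sqrt{\log N})$. The terms $Ne^{-k}$ add up to $O(j_0)$. Thus $|Q^{j_0}|\le N^C$.

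By \eqref{eq:lyap} and \eqref{eq:outside}, $\qs(Q^{j+1})\le(1+C\omega_j^2)\qs(Q^j)$ for $j\ge j_0$. With \eqref{eq:qv} and \eqref{eq:outside}, this gives $|Q^j|\le N^C$ for $j_0\le j\le N$. So for every $\sigma'\ge\sigma$, the function $P(t,\sigma';z)$ grows polynomially on the ray, with an exponent independent of $\sigma'$. It is entire of exponential type. Choose three admissible rays which cut the plane into angles smaller than $\pi$. By the Phragm\'en--Lindel\"of principle,
$$P(t,\sigma';z)=\sum_{k=0}^{k_0}P_k(\sigma')z^k\qquad(\sigma'\ge\sigma),$$
where $P_0=1$ and $P_{k_0}$ is not identically zero.

\medskip
{\bf Step 4: The degree is zero.}
The coefficient of $z^{k_0+1}$ in \eqref{eq:PQ} gives $\Es_\Phi P_{k_0}=P_{k_0}\Es_{\Phi'}$. Suppose that $k_0\ge1$, and let $\mathfrak n\subset\gfrak$ be the range of $P_{k_0}$ at a point where it is nonzero. This subspace is graded and stable under $\Es_\Phi$. Its elements are nilpotent: the eigenvalues of $\ad(Px)$ do not depend on $z$, and $P_{k_0}x=\lim z^{-k_0}Px$.

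The kernel of $\Es_\Phi$ is a Cartan subalgebra, so $\Es_\Phi$ is injective on $\mathfrak n$. It raises the degree by one. Applying it repeatedly to a homogeneous element, we find a nonzero element of $\mathfrak n\cap\gfrak_0$. This element is both nilpotent and semisimple, which is absurd.

Hence $k_0=0$ and $\Es_\Phi=\Es_{\Phi'}$. So $\Phi(t,\cdot)=\Phi'(t,\cdot)$ for all integers $t\le t_1$. Forward uniqueness for \eqref{eq:wave} extends this to all $t\le t_1$. \qed

\subsection{Proof of Theorem \ref{thm:main}: The Matsumoto--Yor property}\

{\bf Step 1: Construction in law.}
Let $Y$ be an affine Whittaker process independent of $X$. Let $\Phi^n$ be the solution on $[-n,\infty)\times\R$ with $\Phi^n(-n,\sigma)=Y_{\sigma-n}$. It is given by Theorem \ref{thm:general} on each quadrant with corner $(-n,\sigma)$, and these solutions are compatible. That theorem and the Markov property of $Y$ show that $r\mapsto\Phi^n(t,r-t)$ is an affine Whittaker process for each $t\ge-n$. It is independent of the later increments of $X$.

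The laws of the pairs $(X,\Phi^n)$, restricted to times $t\ge-n$, are therefore consistent. Kolmogorov's theorem provides a pair $(X,\Phi)$, with $\Phi$ a solution on $\R^2$ driven by $X$. For every $(t,\sigma)$, the path which follows $\Phi(\cdot,\sigma)$ up to time $t$ and then $\Phi(t,\cdot)$ is an affine Whittaker process in the variable $r$. This gives (1) and (2) for $\Lambda=\Phi(\cdot,0)$.

\medskip
{\bf Step 2: Tameness.}
Condition (i) follows from Proposition \ref{prop:entrance} and the Borel--Cantelli lemma. The integral in (ii) is stochastically dominated by
$$\Xi=e^{-\sigma}\sup_{r\le0}V(\Lambda_r)+\int_0^\infty U(r,\Lambda_r)dr .$$
Given $\Lambda_0=x$, Jensen's inequality bounds the mean of the last integral by $-\log\psi(0,x)\le Ce^{C|x|}$. Thus $\E\log^+\Xi<\infty$, and Borel--Cantelli gives (ii).

By absolute continuity, it is enough to check (iii) for a Brownian motion with drift $\mu$. The first two conditions of regularity are laws of large numbers. The terms in \eqref{eq:qv} are independent, and the $j$-th satisfies $\E e^{c\osc^2}\le e^{C/j}$. So their sum exceeds $\kappa\log N$ with probability at most $N^{C-c\kappa}$, which is summable for large $\kappa$.

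\medskip
{\bf Step 3: Filtrations.}
Take two copies of $\Phi$ on $\{t\le t_1\}$, conditionally independent given $\Fc_{t_1}^X$. The proof of Theorem \ref{thm:unique} uses only this half-plane, so the copies coincide. Hence $\Phi$ is adapted. By martingale convergence, its conditional law given the increments of $X$ after time $-n$ tends to a Dirac mass. This also shows that $\Phi^n\to\Phi$ locally uniformly in probability.

Conversely, for $s\le t$ and $\sigma\ge0$,
$$\Phi(s,\sigma)=\Lambda_s+\Phi(t,\sigma)-\Lambda_t-\int_s^t\!\int_0^\sigma\nabla U(s'+u,\Phi(s',u))\,du\,ds' .$$
By Gronwall's lemma, this equation has at most one continuous solution. The increments of $X$ before $t$ are then recovered by letting $\sigma\to\infty$ in \eqref{eq:wave}. The inclusion in (3) is strict because $\P_{t,\Lambda_t}$ is not a Dirac mass. \qed

\section{Proofs in rank one}

We prove Theorem \ref{thm:iterates}. The past of $X$ defines a string, and inverting the spectral parameter of its Weyl function produces a second string. We shall see that $\Phi(t,\cdot)$ describes this second string, while the Pitman transforms compute a staircase approximation to it. The main work is to locate the $n$-th stair.

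We fix a sample path in a set of full probability, and a sequence of times $t=t(n)$ with a finite limit. Limiting objects are taken at the limiting time. It suffices to prove that $\partial_t(X^{(n)}-X)$ converges to $\partial_t(\Tc X-X)$ along every such sequence.

\subsection{Two strings}
Let $y=\alpha X$, $a(s)=e^{-s-y_s}$ and $b(s)=e^{-s+y_s}$. For $p>0$, consider
\begin{equation}\label{eq:riccati}
W=e^yw,\qquad w'=p\,(a-bw^2).
\end{equation}
Read backwards from time $t$, this is the equation of a string with spectral parameter $p$. So it has a unique solution $W(t;p)$ with values in $[0,\infty]$ on the whole line. Let $W^{(n)}(t;p)$ be the solution vanishing at $t_0$. It is the Weyl function of the \emph{backward string}
$$d\gamma_0=e^{y_t}a\,|ds|,\qquad d\gamma_1=e^{-y_t}b\,|ds|,$$
where $s$ runs from $t$ down to $t_0$, followed by an infinite $\gamma_1$-step. By Proposition \ref{prop:krein}(1), $W^{(n)}\to W$.

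\begin{lemma}\label{lem:limit}
The function $z\mapsto W(t;1/z)$ is the Weyl function of a string $\gamma$ made of finitely many steps, followed by the curve
\begin{equation}\label{eq:curve}
d\gamma_0=e^{\alpha\Phi(t,-\log\tau)}d\tau,\qquad d\gamma_1=e^{-\alpha\Phi(t,-\log\tau)}d\tau,\qquad\tau>0 .
\end{equation}
Here $\Phi$ is the tame solution driven by $X^+$. If $m_*$ is defined by $\tau(m_*)=1$, then $\alpha\,\partial_t(\Tc X-X)=2e^{-t}(\gamma_1-\gamma_0)(m_*)$.
\end{lemma}

\begin{proof}
Suppose first that $X=X^+$. The field $\varphi=\alpha\Phi$ solves $\partial_t\partial_\sigma\varphi=4e^{-t-\sigma}\sinh\varphi$. This is the compatibility condition for
$$\partial_t(e^{-\varphi}W)=pe^{-t-\varphi}(1-W^2),\qquad\partial_\sigma W=p^{-1}e^{-\sigma}(e^\varphi-e^{-\varphi}W^2).$$
As in Lemma \ref{lem:flat}, the computation is justified by using the unknown $e^{-y}W$. Both equations act by homographies and preserve $[0,\infty]$ as $t$ and $\sigma$ increase. Start from the value $1$ at $(-k,-k)$ and let $k\to\infty$ along a subsequence. We obtain a common solution on $\R\times(-\infty,\infty]$ with values in $[0,\infty]$. On the line $\sigma=\infty$ it solves \eqref{eq:riccati}. On vertical lines it solves \eqref{eq:string} for the curve \eqref{eq:curve}, with $z=1/p$. Uniqueness in Proposition \ref{prop:krein}(1) identifies the two Weyl functions. The last assertion is \eqref{eq:wave}.

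Next, if $\tilde W$ solves \eqref{eq:riccati} for $S_1X$, differentiation shows that $1/W=d/p+1/\tilde W$ defines a solution for $X$, where $d=e^ta(t)/\int_{-\infty}^ta$. This adds an initial $\gamma_1$-step of length $d$, and $\alpha\,\partial_t(S_1X-X)=2e^{-t}d$. The case of $S_0$ is symmetric.
\end{proof}

We turn to the iterates. Put $(a_0,b_0)=(a,b)$ and
$$I_j=\int_{t_0}^ta_j,\qquad a_{j+1}=b_jI_j^2,\qquad b_{j+1}=a_jI_j^{-2},\qquad d_j=e^ta_j/I_j .$$
Then $I_j$ is the integral used by the $(j+1)$-th transform, and $d_jd_{j+1}=I_j/I_{j+1}$. Let $\gamma^{(n)}$ be the staircase with steps $d_0,d_1,\dots$, which are $\gamma_1$-steps for even $j$ and $\gamma_0$-steps for odd $j$. With $m_n=d_0+\dots+d_{n-1}$, we have
\begin{equation}\label{eq:derivative}
\alpha\,\partial_t(X^{(n)}-X)=2e^{-t}\big(\gamma_1^{(n)}-\gamma_0^{(n)}\big)(m_n).
\end{equation}

\begin{lemma}\label{lem:stairs}
The Weyl function of $\gamma^{(n)}$ is $z\mapsto W^{(n)}(t;1/z)$. Consequently $\gamma^{(n)}\to\gamma$ locally uniformly.
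\end{lemma}

\begin{proof}
Solve $f'=pag$, $g'=pbf$ with $(f,g)(t_0)=(0,1)$. Put $\phi_{-1}=g$ and $\phi_j=I_j^{-1}\int_{t_0}^ta_j\phi_{j-1}$. These are power series in $p^2$ with nonnegative coefficients and constant term $1$. Induction and integration by parts give
$$\phi_{j-1}'=p^2b_jI_j\phi_j,\qquad\phi_{j-1}=\phi_j+\frac{p^2}{d_jd_{j+1}}\phi_{j+1}.$$
The coefficients of $p^2$ show that $\sum(d_jd_{j+1})^{-1}<\infty$. In particular the staircase has infinite length. The functions $R_j=p^{j+1}\phi_j/(d_0\cdots d_j)$, $j\ge-1$, tend to $0$ as $j\to\infty$ and satisfy
\begin{equation}\label{eq:recurrence}
R_{j-1}=\frac{d_j}pR_j+R_{j+1},\qquad R_{-1}=g,\quad R_0=e^yf .
\end{equation}
The ratios $R_0/R_{-1}$, $R_0/R_1$, $R_2/R_1,\dots$ are thus the values at the corners of a positive solution of \eqref{eq:string} with $z=1/p$. The first of them is $W^{(n)}$.
\end{proof}

By \eqref{eq:derivative} and the two lemmas, it remains to prove that $m_n\to m_*$.

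\subsection{Locating the $n$-th stair}
The solution of \eqref{eq:string} for $\gamma^{(n)}$ is the ratio of the two components of a positive decreasing solution of a linear system. We measure the decay of their product by $e^{-2\Theta_n(m;z)}$. Explicitly, using the constancy of the Wronskian with $(A,-B)$,
\begin{equation}\label{eq:theta}
\Theta_n(m;z)=\frac z2\int_0^m\Big(Wd\gamma^{(n)}_1+\frac{d\gamma^{(n)}_0}W\Big)=\log(A+BW_m)+\half\log\frac{W_0}{W_m}.
\end{equation}
This is nondecreasing in $m$. We evaluate it in two ways at $z=Z:=(\log n)^2$. Write $S=e^{-t_0}-e^{-t}$, so that $S\sim n^2/2$.

\begin{lemma}\label{lem:poly}
For $p=i\xi$, let $\mathsf B(s,t;\xi)$ be the propagator of the system $f'=pag$, $g'=pbf$. Almost surely, for $t$ in a compact set, $s\le t$ and $\xi\in\R$,
$$\|\mathsf B(s,t;\xi)^{\pm1}\|\le Ce^{C|s|}(1+\xi^2).$$
\end{lemma}

\begin{proof}
Since $|y_s|=O(1+|s|)$, we may work with $v=(e^{y/2}f,e^{-y/2}g)$, which solves
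$$dv=\half\begin{pmatrix}1&0\\0&-1\end{pmatrix}v\circ dy+i\xi e^{-s}\begin{pmatrix}0&1\\1&0\end{pmatrix}v\,ds .$$
Let $\mathsf M$ be its propagator started at time $-k$. It has determinant one. The term containing $\xi$ is skew-Hermitian and disappears from It\^o's formula for the Hilbert--Schmidt norm. Hence $\E\sup_{[-k,k]}\|\mathsf M\|^j\le e^{C_jk}$ for every $j$, uniformly in $\xi$. Duhamel's formula gives a bound of the same form for $\partial_\xi\mathsf M$. We conclude by the Sobolev inequality
$$\sup_\xi\frac{\|\mathsf M\|^2}{1+\xi^2}\le C\int\frac{\|\mathsf M\|^2+\|\partial_\xi\mathsf M\|^2}{1+\xi^2}d\xi$$
and the Borel--Cantelli lemma, writing the propagator as $\mathsf M(t)\mathsf M(s)^{-1}$.
\end{proof}

\begin{lemma}\label{lem:index}
We have $\Theta_n(m_n;Z)/Z\to1$.
\end{lemma}

\begin{proof}
The function $E=R_{-1}+R_0$ of the variable $p$ is the function $D$ of the string $d\gamma_0=e^{-y_t}b\,ds$, $d\gamma_1=e^{y_t}a\,ds$, read forwards on $[t_0,t]$. Its type is $S$. By Lemma \ref{lem:poly},
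\begin{equation}\label{eq:E}
|E(i\xi)|^{\pm1}\le n^C(1+\xi^2).
\end{equation}
Telescoping with \eqref{eq:recurrence}, the kernel of $\Hc(E)$ equals $\sum_{j\ge0}d_jR_j(p)\overline{R_j(w)}/(p\bar w)$. So the functions $\sqrt{d_j}R_j/p$ form a Parseval frame. The $j$-th vanishes exactly to order $j$ at $0$, so expansions are unique and the frame is an orthonormal basis. For $p>0$, it follows that
\begin{align*}
K_k(p)&:=\sup\big\{|F(p)|^2\ ;\ F\in\Hc(E),\ \|F\|\le1,\ F\text{ vanishes to order $k$ at }0\big\}\\
&\phantom{:}=R_{k-1}(p)R_k(p)/p .
\end{align*}
Therefore $2\Theta_n(m_n;1/p)=\log K_0(p)-\log K_n(p)$.

Take $p=1/Z$. The function $Ee^{-Sp}$ is outer, and $c/Z\le R_0/R_{-1}\le CZ$ by Proposition \ref{prop:krein}(2). So \eqref{eq:E} gives $\log K_0(p)=2Sp+O(\log n)$.

Let $K^0_k$ be the corresponding quantities for $y=0$. In that case $\Hc(E)$ is the Paley--Wiener space of type $S$, we have $d_j=(2j+1)/S$, and $R_j=\sqrt{\pi Sp/2}\,\mathrm I_{j+1/2}(Sp)$ is a modified Bessel function. On functions with a double zero at $0$, division by $p^2$ maps each of the two spaces into the other with norm at most $n^C$. On $|\xi|\ge1$ this follows from \eqref{eq:E}. On $|\xi|\le1$ it follows from Cauchy's estimate for $F''$. Indeed, for a unit vector $F$, the functions $F(\pm p)e^{-Sp}/(1+p)^2$ have Hardy norm at most $n^C$, so $|F|\le n^C$ within distance $1/S$ of $[-i,i]$. Hence
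$$n^{-C}K^0_{n+2}(p)\le K_n(p)\le n^CK^0_{n-2}(p).$$
Debye's expansion \cite[Section 10.41]{DLMF} gives $\log K^0_{n\pm2}(p)=2Sp-n^2/(Sp)+O(\log n)$. Thus $\Theta_n(m_n;Z)=Zn^2/(2S)+O(\log n)$.
\end{proof}

\begin{lemma}\label{lem:type}
Fix $m$ such that $\tau(m)>0$ for the limiting string $\gamma$. Then $\Theta_n(m;Z)/Z\to\tau(m)$.
\end{lemma}

\begin{proof}
Let $D=A+B$ and $\nu$ be attached to $\gamma^{(n)}$ and $m$. By Lemma \ref{lem:stairs}, the values at $z=1$ of $W_0$, $W_m$, $A$ and $B$ converge to positive finite limits. So \eqref{eq:theta} and Proposition \ref{prop:krein}(2) give $\Theta_n(m;Z)=\log D(Z)+O(\log Z)$. Applying Proposition \ref{prop:krein}(4) to $K(\cdot,1)$, we also get
\begin{equation}\label{eq:bessel}
\int\frac{|D(ix)|^2}{1+x^2}\nu(dx)\le C .
\end{equation}
All constants below are uniform in large $n$.

\medskip
{\bf Step 1: A lower bound on the spectral measure.}
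Let $\vartheta$ be the spectral measure of the backward string. It satisfies $\int(1+\xi^2)^{-1}\vartheta(d\xi)\le C$. By Lemma \ref{lem:stairs}, away from $0$ the measure $\nu$ is $x^2$ times the image of $\vartheta$ under $x=1/\xi$.

Let $J$ be a short interval with $|J|\ge S^{-1/3}$, whose center $\xi_0$ stays in a bounded set. Put $T=|J|^{-2}$ and $F(i\xi)=\sinc(T(\xi-\xi_0)/k)^k$ with $k\ge3$. Apply Proposition \ref{prop:krein}(4) and Lemma \ref{lem:poly} to the initial piece of type $T$ of the backward string. This gives $\int|F|^2d\vartheta\ge cT^{-C_0}$, where $C_0$ depends neither on $k$ nor on the bounded set. The part of this integral outside $J$ is $O(T^{-k})$, and $|F|\le1$. Taking $k>C_0$, we obtain $\vartheta(J)\ge c|J|^{2C_0}$. Hence, for each $\delta>0$,
\begin{equation}\label{eq:lower}
\nu([x-\delta,x+\delta])\ge c_\delta(1+|x|)^{-4C_0}\qquad\text{for }|x|\le Z^5 .
\end{equation}

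\medskip
{\bf Step 2: A bound on the imaginary axis.}
Fix an integer $k\ge2C_0+1$. Put
$$F(z)=D(z)e^{z^2/Z^4},\qquad\mathsf K=\sup_{x\in\R}\frac{|F(ix)|}{|2+ix|^k}.$$
Suppose that $\mathsf K>1$. Since $|D(z)|\le e^{m|z|}$, the supremum is attained at some $|x_0|\le mZ^4$, and $|F|\le e^{CZ^4}$ on the lines $\re z=\pm Z^4$. The three lines theorem gives $|F(z)|\le\mathsf K(2+|z|)^ke^{C|\re z|}$ between these lines. By Cauchy's estimate, $|F(ix)|\ge\half\mathsf K|2+ix_0|^k$ for $|x-x_0|\le\delta$, where $\delta$ depends only on $k$ and $m$. Then \eqref{eq:bessel} and \eqref{eq:lower} force $\mathsf K\le C$. In all cases,
\begin{equation}\label{eq:axis}
|D(ix)|\le C(1+|x|)^k\qquad\text{for }|x|\le Z^2 .
\end{equation}

\medskip
{\bf Step 3: Comparison of scales.}
For $2\le z\le Z$, the Poisson formula gives
$$\frac{\log D(z)}z-\frac{\log D(Z)}Z=\frac1\pi\int\log|D(ix)|\Big(\frac1{z^2+x^2}-\frac1{Z^2+x^2}\Big)dx .$$
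The kernel lies between $0$ and $\min((z^2+x^2)^{-1},Z^2x^{-4})$. By Jensen's inequality and the integral bound in Proposition \ref{prop:krein}(3), the negative part of $\log|D|$ contributes $O(z^{-1}\log z)$. By \eqref{eq:axis}, so does the positive part on $|x|\le Z^2$. On $|x|>Z^2$ the positive part is at most $m|x|$, and it contributes $O(Z^{-2})$.

For fixed $z$, the value $D(z)$ converges to its counterpart for $\gamma$. We let $n\to\infty$, then $z\to\infty$, and apply Proposition \ref{prop:krein}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iterates}]
The function $\tau(m)$ is strictly increasing along the curve \eqref{eq:curve}, and $\Theta_n(\cdot\,;Z)$ is nondecreasing. Lemmas \ref{lem:index} and \ref{lem:type} thus give $m_n\to m_*$, which proves the almost sure convergence. The statement in law follows by translating time, since the increments of $X$ are stationary and a constant factor inside the integrals does not affect the increments of the iterates.
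\end{proof}

\appendix
\section{The entrance law}

\begin{proof}[Proof of Proposition \ref{prop:entrance}]
Put $V_0=V-V(0)$. The $\alpha_i$ span $\R^d$ and $\sum c_i\alpha_i=0$. So $V_0$ is convex, and $c|x|^2\le V_0(x)\le C|x|^2e^{C|x|}$.

\medskip
{\bf Step 1: One unit of time.}
Let $\Lambda^n$ have law $\P_{-n,0}$. We show that
\begin{equation}\label{eq:unit}
\E\sup_{-n\le r\le-n+1}|\Lambda^n_r|\le Ce^{-cn}.
\end{equation}
This law is that of a Brownian motion with drift, weighted by $e^{-\mathcal I}/\mathcal Z$, where $\mathcal I=\int_{-n}^\infty e^{-r}V_0(\omega_r)dr$. By the usual small ball estimate on each unit interval, the event $\{|\omega_r|\le e^{r/4}\text{ for }-n\le r\le0\}$ has Wiener probability at least $\exp(-Ce^{n/2})$. On this event, negative times contribute at most $Ce^{n/2}$ to $\mathcal I$. Hence $-\log\mathcal Z\le Ce^{n/2}$. By Jensen's inequality, the weighted mean of $\mathcal I$ is at most $-\log\mathcal Z$. Therefore
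\begin{equation}\label{eq:L2}
\int_{-n}^{-n+2}\E|\Lambda^n_r|^2dr\le Ce^{-n/2}.
\end{equation}

Write $\Lambda^n=u+\xi$ with $u_r=\E\Lambda_r^n$. We use Harg\'e's inequality \cite{Har}: if a Gaussian vector is weighted by a log-concave function, then the mean of any convex function of the centered vector does not increase. So on $[-n,-n+2]$ the $\frac14$-H\"older norm of $\xi$ has exponential moments which are bounded uniformly in $n$. Averaging over windows of length $e^{-n/3}$ and using \eqref{eq:L2}, we get $\E\sup|\xi|^2\le Ce^{-n/6}$ on this interval. Hence $\E V_0(\xi_r)\le Ce^{-n/12}$.

Gaussian integration by parts gives $u''=e^{-r}\E\nabla V(u+\xi)$. At an interior maximum of $|u|$, convexity yields
$$0\ge e^r\langle u,u''\rangle\ge\E V(u+\xi)-\E V(\xi)\ge c|u|^2-Ce^{-n/12}.$$
Also $u_{-n}=0$, and by \eqref{eq:L2} we have $|u_r|\le Ce^{-n/4}$ for some $r\in[-n+1,-n+2]$. This proves \eqref{eq:unit}.

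\medskip
{\bf Step 2: Coupling.}
By Pr\'ekopa's theorem, $h(r,\cdot)$ is log-concave. So if two solutions of $d\Lambda_r=db_r+\nabla\log h(r,\Lambda_r)dr$ are driven by the same Brownian motion $b$, their distance is nonincreasing. Couple the $\Lambda^n$ in this way, and extend them by $0$ before time $-n$. Then
$$\sup_\R|\Lambda^{n+1}-\Lambda^n|\le\sup_{[-n-1,-n]}|\Lambda^{n+1}| .$$
By \eqref{eq:unit}, the sequence converges uniformly to a solution $\Lambda$ which satisfies the stated bound. By the same contraction, any solution tending to $0$ at $-\infty$ is the limit of the $\Lambda^n$ built from its own noise. This gives uniqueness in law.
\end{proof}

\end{document}
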